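\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.3cm,vmargin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\jt}{\langle t\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\begin{document}
\title{Einstein four-manifolds without Killing fields or special holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct complete, simply connected Ricci-flat four-manifolds with an ALG end, which have holonomy $SO(4)$ and carry no Killing field. The same construction gives closed, simply connected Einstein four-manifolds of positive scalar curvature with these two properties. We join Ricci-flat pieces with incompatible symmetries through a collapsed three-torus. The analysis rests on weighted spaces in which the average over the torus and the oscillating part are measured separately.
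\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the equation $\Ric(g)=\lambda g$, $\lambda\geq0$, in dimension four. Its complete solutions have traditionally been found in one of two ways. One can restrict the holonomy, which leads to K\"ahler and hyperk\"ahler geometry, or one can impose a continuous isometry group (see the survey \cite{And08}). This also applies to gravitational instantons, the complete non-compact Ricci-flat four-manifolds with quadratic curvature decay. It is natural to ask whether every gravitational instanton, and every closed positive Einstein four-manifold, has either special holonomy or a local Killing field.

Both classes have seen much recent progress. The ends of hyperk\"ahler instantons are classified \cite{CC21,SZ24}. Without any holonomy assumption, ends with faster than quadratic curvature decay are studied in \cite{CL21}; those with quadratic volume growth are called ALG. Instantons of generic holonomy include the Kerr, Taub-bolt and Chen--Teo metrics \cite{CT11}, those of Li and Sun \cite{LS25}, and periodic metrics with Kasner asymptotics \cite{KRWY22,Ozu26}. All of these are toric, and none is ALG. In the closed case, Ozuch \cite{Ozu26}, Li--Sun \cite{LS26}, Broder--Lafuente \cite{BL26} and Chu--Stern \cite{CS26} have found positive Einstein metrics on infinitely many four-manifolds. To our knowledge, every example so far is locally K\"ahler or has a local Killing field. We show that the answer to the question above is negative in both settings.

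\subsection{Preliminaries}
We write $\Delta=-\nabla^*\nabla$, and $\mathring R$ for the action of the curvature on symmetric $2$-tensors, so that $\mathring Rg=\Ric$. For a $1$-form $\Xi$, let $S_g\Xi$ be the symmetric part of $\nabla\Xi$. Put $G_gh=h-\frac12(\tr h)g$ and $B_g=-\dv G_g$. We use the classical identities \cite{Bes87}
\begin{equation}\label{id}
\begin{gathered}
\Ric'(h)+SBh=\tfrac12\big(\nabla^*\nabla h-2\mathring Rh+\Ric\circ h+h\circ\Ric\big),\\
B\Ric=0,\qquad 2BS=\nabla^*\nabla-\Ric .
\end{gathered}
\end{equation}
On a Ricci-flat manifold, $P=\nabla^*\nabla-2\mathring R$ satisfies $\dv P=\nabla^*\nabla\dv$ and $P\nabla^2u=-\nabla^2\Delta u$.

\begin{df}\label{alg}
A complete four-manifold has an ALG end of angle $\beta$ and order $\sigma>0$, with trivial monodromy, if outside a compact set it is $(r_0,\infty)\times\R/\beta\Z\times\TT^2$ and
\[
|\nabla^j(g-g_\infty)|=O(r^{-\sigma-j})\quad\text{for all }j,\qquad g_\infty=dr^2+r^2d\theta^2+g_{\TT^2},
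\]
where $g_{\TT^2}$ is flat.
\end{df}

Our manifolds are mostly fibred by small tori. We treat them with the idea used by Huneau and V\^alcu \cite{HV21} for the constraint equations on $\R^n\times\TT^m$: the zero mode and the non-zero modes get different weights, and the weight of the latter can be chosen freely.

\subsection{Main result}

\begin{thm}\label{main}
For every sufficiently large integer $k$, there is a complete, simply connected Ricci-flat four-manifold $(M,g)$, of Euler characteristic $2k^2+2k$, such that:
\begin{enumerate}
\item it has an ALG end of order $3/2$, with trivial monodromy and angle comparable to $k^{-5}$;
\item its holonomy group is $SO(4)$;
\item it has no non-zero Killing field, even locally.
\end{enumerate}
\end{thm}

\noindent\textbf{Comments on Theorem \ref{main}.}
\begin{enumerate}
\item The curvature is $O(r^{-7/2})$. In particular, an ALG gravitational instanton need not be locally hyperk\"ahler.
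\item The metric has two cores, separated by a Kasner neck $I\times\TT^3$. The \emph{cap} is the Riemannian Myers--Korotkin--Nicolai metric \cite{Mye87,KN94}, which also occurs as a blow-up limit in \cite{Ozu26}. It is invariant in two directions of $\TT^3$. The \emph{wall} is a square lattice of $k^2$ small Schwarzschild metrics, and is invariant only in the third direction. It acts as a thin shell \cite{Isr66}, which turns the Kasner exponents $(\frac23,\frac23,-\frac13)$ into the flat ones $(0,0,1)$.
\item The wall resembles the lattice of catenoids in \cite{KY10} and the Taub--NUT necks in \cite{HSVZ22}. Its effect on the linearized equation is a ``strange term'' in the sense of \cite{CM82}. Small black holes are glued into static metrics, keeping the static Killing field, in \cite{LR26,McC26}.
\item We do use a large finite isometry group, and we only obtain small angles.
\end{enumerate}

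A second cap can take the place of the flat end when the Einstein constant is positive.

\begin{thm}\label{closed}
For every sufficiently large integer $k$, there is a closed, simply connected four-manifold $(M,g)$ with $\Ric(g)=g$ and Euler characteristic $2k^2+4k$, whose holonomy group is $SO(4)$ and which has no non-zero Killing field, even locally.
\end{thm}

\noindent\textbf{The structure of the paper.} The two theorems are proved together, with $\lambda=0$ and $\lambda=1$ respectively. \textbf{Section \ref{secapp}} defines approximate solutions, and \textbf{Section \ref{secsob}} introduces the function spaces. In \textbf{Section \ref{secell}} we invert the linearized operator, up to one obstruction when $\lambda=0$. In \textbf{Section \ref{secsol}} we solve the equations, remove the obstruction, and study the resulting metrics. Constants are independent of $k$, and $o(1)$ refers to $k\to\infty$.

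\section{The approximate metrics}\label{secapp}

\subsection{The limit profile}
Consider
\begin{equation}\label{prof}
g_*=v^2dt^2+\sum_{i=1}^3f_i(t)^2dx_i^2,\qquad v=f_1f_2f_3,\quad f_2=f_1,\quad \kappa_i=(\log f_i)'.
\end{equation}
The equation $\Ric=\lambda g_*$ reads
\begin{equation}\label{ode}
\kappa_i'=-\lambda v^2,\qquad \sum\kappa_i^2-\Big(\sum\kappa_i\Big)^2=2\lambda v^2 .
\end{equation}
For $\lambda=0$ we take
\[
(f_1,f_3)=(e^{2t},e^{-t})\quad(t\leq0),\qquad (f_1,f_3)=(1,e^t)\quad(t\geq0),
\]
and we call the flat region $t\geq1$ \emph{the end}. For $\lambda=1$ we take the even functions given by
\[
f_1^3=\frac{4e^{4t}}{3+e^{4t}},\qquad f_3^3=\frac{4e^{-2t}}{3+e^{4t}}\qquad(t\leq0).
\]
In this case there is no end, and everything done for $t<0$ is repeated for $t>0$ by reflection.

In both cases \eqref{ode} holds for $t\neq0$, and
\begin{equation}\label{kink}
\log f_1=-|t|+u_1(t),\qquad\log f_3=|t|+u_3(t),
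\end{equation}
where the $u_i$ are $C^1$, piecewise smooth, and vanish at $0$. For $t<0$, set $r=\frac13e^{3t}$ and $n=3$ if $\lambda=0$, and set $r=\frac23e^{2t}$ and $n=2$ if $\lambda=1$. Up to a relative error $O(r^2)$, $g_*$ is a Kasner metric
\begin{equation}\label{kas}
dr^2+c\,r^{4/3}(dx_1^2+dx_2^2)+c'r^{-2/3}dx_3^2 .
\end{equation}

\subsection{The two Ricci-flat models}
Both models have the Weyl form
\begin{equation}\label{weyl}
e^{2\nu}(d\rho^2+dz^2)+l_1^2d\phi_1^2+l_2^2d\phi_2^2,\qquad l_1^2=\rho e^V,\quad l_2^2=\rho e^{-V}.
\end{equation}
Such a metric is Ricci-flat exactly when $V(\rho,z)$ is harmonic in $\R^3$, with $(\rho,z)$ as cylindrical coordinates, and
\begin{equation}\label{nu}
\nu_\rho=\frac\rho4(V_\rho^2-V_z^2)-\frac1{4\rho},\qquad\nu_z=\frac\rho2V_\rho V_z .
\end{equation}
The axis $\rho=0$ is divided by \emph{corners} into \emph{rods}. On each rod, one of the two circles closes smoothly.

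\emph{The cap $\cC$.} Here $z\in\R/2\pi\Z$ and the corners are $z=\pm z_0$, $z_0=\pi/2$. The function $V$ behaves like $\log\rho$ on $|z|<z_0$ and like $-\log\rho$ on the other rod. Both $V$ and $\nu+\frac14\log\rho$ decay exponentially, with all derivatives, as $\rho\to\infty$. For a suitable common period of $\phi_1,\phi_2$, the metric is smooth and complete \cite[Theorem 4 and \S4.1, $n=2$]{KRWY22}. It is invariant under the reflection of each of $z,\phi_1,\phi_2$, and under $(z,\phi_1,\phi_2)\mapsto(z+\pi,\phi_2,\phi_1)$. With $s=\frac43\rho^{3/4}$ as radial variable, it approaches a metric of the form \eqref{kas} faster than any power of $s$.

\emph{The Schwarzschild manifold $\cS=\R^2\times S^2$.} Its metric is
\begin{equation}\label{schw}
\frac{R-m}{R+m}\,dx_3^2+\frac{R+m}{R-m}\big(dR^2+(R^2-m^2)g_{S^2}\big),\qquad R\geq m,\quad x_3\in\R/8\pi m\Z .
\end{equation}
The functions $(x_0,x_1,x_2)=R\omega$, $\omega\in S^2$, are smooth and harmonic. The metric has the form \eqref{weyl}, where $\phi_1=x_3$, $\phi_2$ is the angle around the $x_0$-axis, $z=x_0$, $z_0=m$, and
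\[
e^V=\frac{d_--z-m}{\rho\,(d_+-z+m)},\qquad d_\pm=\sqrt{\rho^2+(z\mp z_0)^2}.
\]

In both models, $\rho^2$ and $dz$ are smooth on the manifold and $\rho V_\rho$ is bounded. Near the interior of a rod, $\nu$ and one of $V\pm\log\rho$ are smooth functions of $(\rho^2,z)$. Near the corners,
\begin{equation}\label{corner}
V_z=\pm d_\pm^{-1}+O(1),\qquad e^{2\nu}\asymp d_\pm^{-1}.
\end{equation}

\subsection{Gluing}
Multiply the metric of $\cC$ by $\delta^2$ and put $r=\delta s$. Its asymptotic model becomes \eqref{kas}, with $x_1,x_2,x_3$ proportional to $\phi_1,\phi_2,z$. The periods are $C_1\delta^{1/3}$, $C_1\delta^{1/3}$ and $C_3\delta^{4/3}$, for fixed $C_1,C_3>0$. We define $\delta,a,m,\ell$ by
\[
C_1\delta^{1/3}=ka,\qquad kC_3\delta^{4/3}=\ell=8\pi m=4a^2 .
\]
Thus $\delta\asymp k^{-9/2}$ and $a\asymp k^{-5/2}$. We put $T=\log k$. The $k$-fold cover of $\cC$ in the $z$ direction closes off $\R\times\TT$ at $t=-\infty$, where
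\[
\TT=\R^3/(ka\Z\times ka\Z\times\ell\Z).
\]

Write $x_0=t$, and let $R$ be the Euclidean distance from $(x_0,x_1,x_2)$ to $\{0\}\times(a\Z)^2$. Remove $\{R<m\}$ and collapse the $x_3$-circles over $\{R=m\}$, as in \eqref{schw}. This defines $M$. The function
\[
U=|t|-a\sum_{p\in\Z^2\setminus0}\frac{e^{-2\pi|p||t|/a}}{2\pi|p|}\cos\frac{2\pi(p_1x_1+p_2x_2)}a
\]
is the periodic Green function of the lattice. It is harmonic for $R>0$, and $\partial^j(U+m/R)=O(a^{1-j})$ for $R\leq a/4$.

Fix a smooth function $\chi$ with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The \emph{wall metric} is given by \eqref{prof} and \eqref{kink}, after replacing $|t|$ by $U$ and $u_i$ by
\[
u_i'(0)t+\chi(2|t|/a)\big(u_i-u_i'(0)t\big).
\]
We define $g_0$ to be:
\begin{itemize}
\item the rescaled cap metric for $r\leq\delta^{1/2}$;
\item the metric \eqref{schw}, centred at the nearest lattice point, for $R\leq a^{3/2}$;
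\item the wall metric for $R\geq2a^{3/2}$ and $|t|\leq\frac12$;
\item the metric $g_*$ for $|t|\geq1$, outside $\{r\leq2\delta^{1/2}\}$.
\end{itemize}
In between we interpolate with $\chi(r/\delta^{1/2})$, $\chi(R/a^{3/2})$ and $\chi(2|t|)$.

Let $\Gamma$ be the finite group generated by the translations of $x_1$ and $x_2$ by $a$, the reflections of $x_1$, $x_2$ and $x_3$, the map $(x_1,x_2,x_3)\mapsto(x_2,x_1,x_3+\ell/2k)$ and, if $\lambda=1$, the map $t\mapsto-t$. It acts isometrically on $(M,g_0)$. \emph{Invariant} means $\Gamma$-invariant. \emph{Periodic} means invariant under the translations of $x_1,x_2,x_3$ by $a,a,\ell/k$ respectively.

Unless stated otherwise, operators and norms on $M$ are those of $g_0$. Integrals are taken against $d\mu=dV_{g_0}/(k^2a^2\ell)$. For $g_*$ this measure is $v^2dt\,dx$, where $dx$ is the Haar probability measure of $\TT$.

We fix smooth, positive, invariant weights $w,\Theta,\varpi$, comparable to the following.
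\[
\begin{array}{l|ccc}
&w&\Theta&\varpi\\\hline
t\leq-1\text{, including the cap}&\delta+r&w^{-2}&1\\
|t|\leq1&R&1+a^2w^{-3}&1\\
\text{the end}&e^t&w^{-2}e^{-3t/2}&e^{3t/2}
\end{array}
\]
We choose them so that the $j$-th derivatives of their logarithms are $O(w^{-j})$. Note that $w^2\Theta\leq C$ and $\int\Theta\leq CT$.

After unwrapping the short circles, $w(p)^{-2}g_0$ has uniformly bounded geometry, to all orders, on a ball of fixed radius around each point $p$. We call these balls \emph{charts}. The norm $\|\cdot\|_{j,\alpha}$, with $\alpha\in(0,1)$ fixed, is the supremum over all charts of the scale-invariant H\"older norm, which controls $w^i|\nabla^i\cdot|$ for $i\leq j$.

Away from $\{R<2m\}$ and $\{s<1\}$, we write tensors as matrices in the frame $(e_0,\dots,e_3)$ obtained by applying $((g_0)_{ij})^{-1/2}$ to the coordinate frame. Let $K_{ij}$ be the sectional curvature of $e_i\wedge e_j$. Put
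\[
\Omega(L,\tau)=\{|t|\leq\tau,\ R\geq Lm\},\qquad N=1+a^2w^{-2}.
\]

\begin{lm}\label{err}
We have $|\Rm|\leq C\Theta$. The error $\cE=\Ric(g_0)-\lambda g_0$ vanishes on the end, and
\[
\|w^2\cE\|_{0,\alpha}\leq Ca,\qquad\|\cE\|_{L^1}\leq Ca^{1/2}.
\]
On $\Omega(2,1)$ the connection coefficients of the frame are $O(N)$. For fixed $L\geq2$ and $\tau\in(0,1]$, and for $k$ large,
\begin{equation}\label{curv}
\int_{\Omega(L,\tau)}N^2\leq C(\tau+L^{-1}),\qquad\Big|\int_{\Omega(L,\tau)}K_{ij}-\cW_{ij}\Big|\leq C(\tau+L^{-1}).
\end{equation}
Here $\cW_{03}=\cW_{12}=-\frac43$, and $\cW_{ij}=\frac23$ for the four other pairs.
\end{lm}

\begin{proof}
For $r\leq2\delta^{1/2}$ we have $\cE=O(1)$, and this region has measure $O(\delta)$. On $|t|\leq1$,
\[
\big|U-|t|\big|\lesssim a^2/w,\qquad|\partial U|\lesssim N,\qquad|\partial^2U|\lesssim a^2/w^3 .
\]
In the curvature of the wall metric, freeze the coefficients of $\partial^2U$ at their Euclidean values. The resulting error and all other terms are $O(N^2)$. The frozen terms are the linearized curvature of $e^{2U}dx_3^2+e^{-2U}(dx_0^2+dx_1^2+dx_2^2)$. Hence
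\begin{equation}\label{K}
K_{i3}=-\partial_i^2U+O(N^2),\qquad K_{ij}=\partial_i^2U+\partial_j^2U+O(N^2)\qquad(i,j\leq2).
\end{equation}
The frozen terms do not contribute to $\Ric$, since $U$ is harmonic. So $\cE=O(a^4w^{-4})$ for $|t|\leq a$. For $|t|\geq a$, comparison with the exact solution $g_*$ gives $\cE=O((|t|/a)e^{-2\pi|t|/a})$, which obeys the same bound.

On $R\asymp a^{3/2}$ the two metrics being glued differ by $O(a)$, with scale-invariant derivatives, and $aw^{-2}\asymp a^4w^{-4}$. For $R\leq a^{3/2}$ we have $\cE=-\lambda g_0$. Thus $|\cE|\lesssim a^4w^{-4}$ for $w\gtrsim a^{3/2}$, and similarly for its derivatives. Expanding \eqref{schw} shows that \eqref{K} holds on all of $\Omega(2,1)$.

On $|t|\leq1$, the set $\{w\asymp w_0\}$ has measure comparable to
\begin{equation}\label{meas}
\min(w_0^3/a^2,\,w_0).
\end{equation}
The bounds on $\cE$ and on $\int N^2$ follow. Replacing $d\mu$ by $dt\,dx$ changes the integrands in \eqref{K} by $O(N^2)$. Finally $4\pi m=2a^2$, so the divergence theorem gives
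\[
\int_{\Omega(L,\tau)}\partial_i^2U\,dt\,dx=2\delta_{i0}-\tfrac23+o(1).\qedhere
\]
\end{proof}

\section{Weighted spaces on the glued manifold}\label{secsob}

For invariant tensors of a given type, let $H$ be the Hilbert space with norm
\[
\|h\|_H^2=\int|\nabla h|^2+\Theta|h|^2 .
\]
We put $\jt=1+|t|$, extended as a constant over $\{s\leq1\}$. Then $\jt\leq CT$ except on the end.

Near the wall, $\|w^{-1}\|_{L^2}$ is of order $a^{-1/2}$, so the natural weight $w^{-1}$ is too strong for constants. It becomes admissible once the average has been removed.

\begin{prp}\label{hardy}
Let $\varphi$ be a periodic function, and let $\varphi_0$ be its mean over $\{|t|\leq2a,\ R\geq a/8\}$. Then
\begin{equation}\label{H}
\int\frac{|\varphi-\varphi_0|^2}{w^2\jt^2}\leq C\int|\nabla\varphi|^2,
\end{equation}
and the same holds with both integrals restricted to $\Omega(2,1)$. Moreover:
\begin{enumerate}
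\item $|\varphi_0|\leq C\|\varphi\|_H$ and $\|\varphi-\varphi_0\|_H\leq CT\|\nabla\varphi\|_{L^2}$.
\item With $[f]=\|f\|_{L^1}+\sup\varpi w^2|f|$, we have the multiplication properties
\begin{equation}\label{mult}
\int|f|\varphi^2\leq CT^2[f]\,\|\varphi\|_H^2,\qquad\int|f\varphi|\leq CT[f]\,\|\varphi\|_H .
\end{equation}
\item The mean of $|\varphi-\varphi_0|^2$ over a chart is at most $C\jt^2\|\nabla\varphi\|^2_{L^2}$. For a chart in $\Omega(2,1)$, it is at most $C(w+a^2/w)\|\nabla\varphi\|^2_{L^2(\Omega(2,1))}$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $u=\varphi-\varphi_0$. On the set defining $\varphi_0$ we have $w\asymp a$, and \eqref{H} is the Poincar\'e inequality on one period cell. We propagate it along rays and along $t$-lines with the Hardy inequalities
\begin{align*}
\int_{2m}^{a/4}u^2dR&\lesssim\int_{2m}^{a/4}R^2u'^2dR+\int_{a/8}^{a/4}u^2dR,\\
\int_a^{t_1}\frac{u^2}{t^2}dt&\lesssim\int_a^{t_1}u'^2dt+a^{-2}\int_a^{2a}u^2dt .
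\end{align*}
The second applies because, for $|t|\geq a$ and outside $\{s<1\}$,
\[
w^{-2}\jt^{-2}d\mu\asymp t^{-2}dt\,dx,\qquad|\nabla u|^2d\mu\gtrsim(\partial_tu)^2dt\,dx .
\]
The remaining pieces $\{R\leq4m\}$ and $\{s\leq2\}$ consist of rescaled copies of fixed compact subsets of $\cS$ and $\cC$. There we use the Poincar\'e inequality again. This proves \eqref{H}.

Since $\Theta\gtrsim1$ on $|t|\leq1$, we get the bound on $\varphi_0$. The rest of (1) and the first inequality in \eqref{mult} follow from $\jt^2\leq CT^2\varpi$. The second inequality follows by Cauchy--Schwarz.

By periodicity, the mean over a chart is bounded by $C$ times the mean over the union of the translates of a comparable neighbourhood in $M$. This union has measure $\gtrsim w^2$ everywhere, and comparable to \eqref{meas} on $|t|\leq1$. So \eqref{H} gives (3).
\end{proof}

Over $\{|t|\geq a\}\setminus\{s<1\}$, the \emph{zero mode} $\bar h$ of a tensor is its average under $\TT$. Fix $\tau>0$. For $|t|\geq\tau$, a period cell has diameter at most $C_\tau(k^{-1}+s^{-1})w$, where $s=r/\delta$, and $s^{-1}$ is omitted when $\lambda=0$ and $t>0$. Hence, for periodic $h$,
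\begin{equation}\label{osc}
|h-\bar h|\leq C_\tau(k^{-1}+s^{-1})\sup_{\{t\}\times\TT}\big(|h|+w|\nabla h|\big).
\end{equation}

\begin{cor}\label{forms}
For $k$ large, every invariant $1$-form $\Xi\in H$ satisfies
\[
\|\Xi\|_H\leq CT\|\nabla\Xi\|_{L^2},\qquad\|\Xi/w\|_{L^2(\mathrm{end})}\leq C\|\nabla\Xi\|_{L^2},\qquad\lambda\|\Xi\|_{L^2}^2\leq\tfrac23\|\nabla\Xi\|_{L^2}^2 .
\]
\end{cor}

\begin{proof}
We first work with $g_*$, on the end or on a fixed region $\tau\leq|t|\leq1/\tau$. The zero mode and the remainder are orthogonal, and so are their covariant derivatives. The reflections force $\bar\Xi$ to be a multiple of $dt$, so $|\nabla\bar\Xi|^2\geq v^{-2}\sum\kappa_i^2\,|\bar\Xi|^2$. The factor $v^{-2}\sum\kappa_i^2$ is $\gtrsim v^{-2}$, and it is at least $2\lambda$ by \eqref{ode}. For $\Xi-\bar\Xi$, the Poincar\'e inequality on a period cell gives the integrated inequality with a factor $\gtrsim k^2v^{-2}$.

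On these regions $g_0-g_*$ is zero or exponentially small. This proves the second estimate, and
\[
(2\lambda-o(1))\int_{\tau\leq|t|\leq1/\tau}|\Xi|^2\leq\int|\nabla\Xi|^2 .
\]
It also controls $\Xi$ in $L^2(-2\leq t\leq-1)$. So $\varphi=|\Xi|$ has $\varphi_0\leq C\|\nabla\Xi\|_{L^2}$ by \eqref{H}, and the first estimate follows.

If $\lambda=1$, the complement of $\{\tau\leq|t|\leq1/\tau\}$ has measure $O(\tau)$, and $w\jt\leq C\tau$ on it for large $k$. By \eqref{H}, it contributes at most $C\tau\|\nabla\Xi\|_{L^2}^2$ to $\int|\Xi|^2$. It remains to fix $\tau$ small.
\end{proof}

Let $D=\diag(1,-1,-1,1)$. It is parallel on the end. Put $\chi_\infty=\chi(t-1)$ if $\lambda=0$, and $\chi_\infty=0$ if $\lambda=1$.

\begin{df}
The space $X$ consists of the invariant symmetric $2$-tensors $h=\chi_\infty(c_1g_0+c_2D)+h_1$, with $c_1,c_2\in\R$ (both zero if $\lambda=1$), such that
\[
\|h\|_X=\|h\|_H+|c_1|+|c_2|+\|\varpi h_1\|_{2,\alpha}<\infty .
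\]
The space $Y$ consists of the invariant symmetric $2$-tensors $f$ such that
\[
\|f\|_Y=\|f\|_{H^*}+\|\varpi w^2f\|_{0,\alpha}<\infty .
\]
\end{df}

By Lemma \ref{err} and \eqref{mult}, $\|\cE\|_Y\leq CTa^{1/2}$.

\section{Elliptic theory on the glued manifold}\label{secell}

Let $\mathring W$ be the action of the Weyl tensor of $g_0$, and set
\[
Ph=\nabla^*\nabla h-2\mathring Wh-\tfrac{2\lambda}3\big((\tr h)g_0-h\big).
\]
This differs from $\nabla^*\nabla h-2\mathring Rh$ by a contraction of $\cE$ with $h$. It preserves trace-free tensors, and acts on the trace by $\nabla^*\nabla-2\lambda$.

For $\lambda=0$ we need two more invariant tensors,
\[
\hat h=\chi_\infty\,e^3\otimes e^3,\qquad\psi=m^{-1}\big(1-\chi(R/2m)\big)\nabla^2t .
\]
The first changes the angle of the end. The second is trace-free, and corresponds to moving the wall. For $\lambda=1$ we put $\hat h=\psi=0$, and the numbers $b,c$ below are zero.

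\begin{thm}\label{inv}
For $k$ large, the map
\[
\mathcal L:X\times\R^2\to Y,\qquad\mathcal L(h,b,c)=\tfrac12Ph+b\Ric'(\hat h)-c\psi,
\]
has a right inverse of norm at most $T^C$.
\end{thm}

The main point is a spectral gap.

\begin{thm}\label{gap}
Let $k$ be large, and let $h\in H$ be a non-zero trace-free symmetric $2$-tensor such that
\begin{equation}\label{eig}
Ph=\eta\,\Theta h+c\psi,\qquad\int\langle h,\psi\rangle=0,
\end{equation}
for some $\eta,c\in\R$. Then $|\eta|>T^{-30}$.
\end{thm}

We study $P$ on the profile in Section \ref{secmodes} and on the two models in Section \ref{secmodels}. The theorems are proved afterwards.

\subsection{Analysis of $P$ on zero and non-zero modes}\label{secmodes}
The zero mode of an invariant symmetric $2$-tensor has the form $\diag(y_0,y_1,y_1,y_3)$. The trace-free matrices of this form make up a plane $\Pi$, with orthogonal basis $D$ and $D'=\diag(-1,0,0,1)$.

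\begin{lm}\label{zero}
Let $y(t)\in\Pi$ and $F=\diag(-\sum\kappa_i,\kappa_1,\kappa_2,\kappa_3)$. For the metric $g_*$ and $t\neq0$,
\[
v^2Py=-y''+Qy,\qquad v\,(\dv y)(e_0)=y_0'-\langle y,F\rangle,
\]
where $Q(t)$ is the non-negative symmetric operator on $\Pi$ given by
\[
\langle Qy,y\rangle=2\langle y,F\rangle^2+8\lambda v^2y_0^2 .
\]
\end{lm}

\begin{proof}
Put $q_i=y_i-y_0$, so that $\langle y,F\rangle=\sum\kappa_iq_i$. From $\nabla_{e_i}e_0=v^{-1}\kappa_ie_i$ we get the divergence formula, and $v^2|\nabla y|^2=|y'|^2+2\sum\kappa_i^2q_i^2$. We have $v^2K_{ij}=-\kappa_i\kappa_j$ for $i,j\geq1$, and each row of $(K_{ij})$ has sum $\lambda$. Therefore
\begin{align*}
-v^2\langle\mathring Ry,y\rangle&=-\lambda v^2|y|^2+v^2\sum_{0\leq i<j}K_{ij}(y_i-y_j)^2\\
&=\lambda v^2\Big(\sum q_i^2-|y|^2\Big)+2\sum_{1\leq i<j}\kappa_i\kappa_jq_iq_j .
\end{align*}
As $y$ is trace-free, $\sum q_i^2-|y|^2=4y_0^2$. Hence
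\[
v^2\big(|\nabla y|^2-2\langle\mathring Ry,y\rangle\big)=|y'|^2+\langle Qy,y\rangle .\qedhere
\]
\end{proof}

On the end, $QD=0$ and $QD'=4D'$.

\begin{lm}\label{reg}
For $k$ large and $h\in H$, we have $\|h\|_X\leq C\big(T\|h\|_H+\|\varpi w^2Ph\|_{0,\alpha}\big)$. The same holds with $\varpi$ replaced by $\varpi^{2/3}$ on both sides.
\end{lm}

\begin{proof}
By Proposition \ref{hardy}, the mean of $|h|^2$ over a chart is at most $C\jt^2\|h\|_H^2$. Interior Schauder estimates give the claim on the complement of the end. They also give bounds growing like $\jt$ on the end, with no factor $T$.

On the end, $P$ commutes with averaging. Let $n_j$ be the $C^{2,\alpha}$ norm of $h-\bar h$ on $j\leq t\leq j+1$, and let $A=\|\varpi w^2Ph\|_{0,\alpha}$. The Schauder estimates and \eqref{osc}, applied to $h-\bar h$, give
\[
n_j\leq CAe^{-3j/2}+Ck^{-1}\max(n_{j-1},n_j,n_{j+1}),\qquad j\geq2 .
\]
Multiply by $\min(e^{3j/2},Je^{-j})$ and take the supremum, which is finite. Absorbing the last term and letting $J\to\infty$, we get $n_j\leq C(A+n_1)e^{-3j/2}$.

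The components of $\bar h$ along $g_0$ and $D$ satisfy $y''=O(Ae^{-3t/2})$ and $y'\in L^2(dt)$. So they are constant up to $O(Ae^{-3t/2})$. The component along $D'$ satisfies $y''-4y=O(Ae^{-3t/2})$ and grows at most linearly, so it is $O((A+\|h\|_H)e^{-3t/2})$. The exponent $3/2$ can be replaced by $1$ throughout.
\end{proof}

\subsection{The kernel of $P$ on the models}\label{secmodels}

\begin{lm}\label{rigid}
On $\cC$ or $\cS$, let $h$ be a trace-free solution of $Ph=0$ which tends to zero at infinity. Assume that $h$ is invariant under the translations of $\phi_1,\phi_2$ and under $\phi_1\mapsto-\phi_1$. On $\cC$, assume also invariance under $\phi_2\mapsto-\phi_2$. Then $h$ is a multiple of $\nabla^2z$.
\end{lm}

\begin{proof}
Let $g$ be the metric of the model, and write $s=R$ on $\cS$. Interior estimates on local covers give $|\nabla h|=o(1/s)$. Since $\nabla^*\nabla\dv h=0$, the maximum principle gives $\dv h=0$. Hence $\Ric'(h)=0$. We treat separately the parts of $h$ which are odd and even under $\phi_2\mapsto-\phi_2$.

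Let $*$ be the Hodge star of the half-plane $\rho>0$, with the metric $e^{2\nu}(d\rho^2+dz^2)$. We use the following consequence of Stokes' theorem. If a $1$-form $\xi$ is bounded near an interior point of a rod, then $*d\xi$ cannot have a fixed sign and size $\gtrsim1/\rho$ there.

\emph{The odd part.} This occurs only on $\cS$. Write $h=l_2^2(d\phi_2\otimes\xi+\xi\otimes d\phi_2)$, with $\xi$ a $1$-form on the half-plane. By symmetry $h$ vanishes where $l_2=0$. So $|\xi|$ is locally bounded and $o(1/s)$. The mixed components of $\Ric'(h)=0$ say that $\rho\,l_2^2*d\xi$ is constant, and by the remark above this constant is zero.

Thus $\xi=du$, with $u$ locally Lipschitz, and $\dv h=0$ reads $\dv(l_2^2\nabla u)=0$. The oscillation of $u$ on $\{s=s_0\}$ tends to zero as $s_0\to\infty$. By the weak maximum principle, $u$ is constant.

\emph{The even part: return to Weyl coordinates.} A dot denotes the first variation in the direction $h$, with $\rho=l_1l_2$ and $V=\log(l_1/l_2)$. The Ricci-flat equations contain $d*d\rho=0$. So the variation of $*d\rho=dz$ is closed, and we write it as $d\dot z$. In Euclidean norms,
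\[
|\dot\rho|/\rho+|\dot V|\leq C|h|_g,\qquad|d\dot z|\leq C\big(|h|_g+\rho e^\nu|\nabla h|_g\big).
\]
Since $\rho e^\nu\leq C(1+s)$, the function $\dot z$ is Lipschitz and $d\dot z\to0$ at infinity. On $\cC$, the period of $d\dot z$ therefore vanishes. We normalize $\dot z$ so that $\dot z(0,\pm z_0)=\pm\beta$.

Let $Z=\dot\rho\,\partial_\rho+\dot z\,\partial_z$. The variation $h-L_Zg$ changes neither $\rho$ nor $*d\rho$, so it preserves the conformal structure of the half-plane. It is therefore tangent to the family \eqref{weyl}, and the corresponding variation of $V$,
\[
\Psi=\dot V-\dot\rho V_\rho-\dot zV_z,
\]
is harmonic off the axis. It tends to zero at infinity and is bounded near the interior of the rods. By \eqref{corner}, it equals $-\beta/d_\pm+O(1)$ near the corners. A line is removable for bounded harmonic functions in $\R^3$, so these poles are the only singularities of $\Psi$.

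On $\cC$, the mean of $\Psi$ over $z$ is then a constant plus a non-zero multiple of $\beta\log\rho$. Hence $\beta=0$ and $\Psi=0$. On $\cS$, we get $\Psi=-\beta(d_+^{-1}+d_-^{-1})=\beta\,\partial_mV$. In both cases \eqref{nu} gives
\begin{equation}\label{rest}
h-L_Zg=\beta\,\partial_mg+c\,e^{2\nu}(d\rho^2+dz^2),
\end{equation}
with $c$ constant. The first term is absent on $\cC$.

\emph{The even part: smoothness at the rods.} Consider the variation of $|dl_i|^2$ near the interior of a rod where $l_i=0$. With $e=\partial_{\phi_i}/l_i$, the variation in the direction $h$ is
\[
h(e,e)|dl_i|^2-h(\nabla l_i,\nabla l_i)+l_i\langle dl_i,d(h(e,e))\rangle .
\]
It tends to zero at the rod, because $h$ is a multiple of $g$ on the normal plane. The variation in the direction $L_Zg$ is $Z(|dl_i|^2)$. It also tends to zero, because $Z$ is bounded and $|dl_i|^2$ is a smooth function of $(\rho^2,z)$, constant on the rod.

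On $\cS$, the value of $|dl_i|^2$ on its rod is $1$ for $i=2$, and $(4m)^{-2}$ for $i=1$. So in \eqref{rest}, the rod $l_2=0$ gives $c=0$ for both models. The rod $l_1=0$ then gives $\beta=0$.

\emph{The even part: the gauge.} Now $h=L_Zg$, and $Z$ vanishes at the corners. By \eqref{corner}, the form $\xi=e^{2\nu}(\dot\rho\,d\rho+\dot z\,dz)$ is locally bounded in the Euclidean norm. It also has sublinear growth in $\R^3$. The equations $\tr h=0$ and $\dv h=0$ give $\dv\xi=0$ and $\dv d\xi=0$. The latter says that $\rho*d\xi$ is constant, hence zero.

So $\xi=du$, where $u$ is an axisymmetric harmonic function on $\R^3$ with sublinear gradient. Therefore $du$ is a multiple of $dz$, and $h=2\nabla^2u$.
\end{proof}

\begin{lm}\label{flux}
Let $h$ be a trace-free solution of $Ph=0$ on $\cS$, invariant under the translations and the reflection of $x_3$. Assume that its matrix tends to $A\in\Pi$ at infinity. If $A=0$, then $h$ lies in the span of $\nabla^2x_0,\nabla^2x_1,\nabla^2x_2$. In general, for $A'\in\Pi$ and the outer unit normal $\mathbf n$,
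\[
\lim_{L\to\infty}\frac1{8\pi m}\int_{R=Lm}\langle\nabla_{\mathbf n}h,A'\rangle\,d\mathrm{area}=\frac{16\pi m}3\langle A,A'\rangle .
\]
\end{lm}

\begin{proof}
The solutions with $A=0$ form a Banach space in the supremum norm, on which $SO(3)$ acts continuously. Its finite-dimensional irreducible subspaces span a dense subspace. Each of them contains a non-zero axisymmetric element, hence $\nabla^2x_0$ by Lemma \ref{rigid}. This proves the first claim.

Since $\nabla^2x_i=O(R^{-2})$ and $\nabla^3x_i=O(R^{-3})$, it now suffices to compute the flux of one solution for each diagonal trace-free limit $A$.

If $A_3=0$, the function $q=\frac12(R^2-\frac13m^2)A(\omega,\omega)$ is smooth and harmonic, so $P\nabla^2q=0$. For $i,j\leq2$, and up to $O(m^2R^{-2})$,
\begin{align*}
(\nabla^2q)_{ij}&=A_{ij}+\frac mR\big(-2A_{ij}+\omega_i(A\omega)_j+\omega_j(A\omega)_i-A(\omega,\omega)\delta_{ij}\big),\\
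(\nabla^2q)_{33}&=\frac mRA(\omega,\omega).
\end{align*}

If $A=\diag(1,1,1,-3)$, take $q(R)$ with $q'=(R^2+4mR+7m^2)/(R+m)$. Then $\Delta q=3$, and $4\nabla^2q-3g$ is a spherically symmetric trace-free solution with limit $A$. Its last entry is $-3+4m/R+O(m^2R^{-2})$.

In both cases the mean of the matrix over the sphere is $(1-\frac{4m}{3R})A+O(m^2R^{-2})$, and the expansion can be differentiated. The frame is parallel along radial geodesics, so the formula follows.
\end{proof}

\subsection{Proof of Theorem \ref{gap}}
Suppose that \eqref{eig} has solutions $h=h_k$ with $|\eta|\leq T^{-30}$, along a sequence $k\to\infty$. We pass to subsequences freely.

\medskip\emph{Step 1: the limits.} On the end, Proposition \ref{hardy} and Schauder estimates give $h=O(\jt)$. So $h$ is bounded, by Lemma \ref{reg} with the weight $\varpi^{2/3}$. We normalize $\sup|h|=1$. Testing \eqref{eig} against $m^2\psi$ shows that $c$ is bounded. Hence all the norms $\|h\|_{j,\alpha}$ are bounded.

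After rescaling, $h$ converges locally smoothly to bounded trace-free tensors $h_\cC$ on $\cC$ and $h_\cS$ on $\cS$. The cyclic groups of order $k$ in $\Gamma$ become dense in the corresponding circles. So $h_\cC$ is independent of $\phi_1,\phi_2$, and $h_\cS$ is independent of $x_3$. Both are invariant under the reflections in $\Gamma$.

We have $Ph_\cC=0$, and $Ph_\cS$ equals $\lim c$ times the rescaled $\psi$. Pairing the latter equation with $\nabla^2x_0=O(R^{-2})$ produces no boundary term. Thus $c\to0$ and $Ph_\cS=0$.

Let $y_k(t)\in\Pi$ be the $g_*$-trace-free part of $\bar h$. On compact subsets of $\R\setminus\{0\}$, it converges to a bounded solution $y$ of $y''=Qy$.

\medskip\emph{Step 2: the neck.} We claim that
\begin{equation}\label{slope}
|y_k'|\leq C(s^{-1}+r+T^{-2})\qquad\text{for }s\geq1,\ t\leq-1 .
\end{equation}
In this region $g_0-g_*=O(s^{-3}+\delta)$, with scale-invariant derivatives. Hence
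\[
y_k''=Qy_k+O(s^{-3}+T^{-30}).
\]
We have $F=F_0+O(r^2)$, where $F_0=n\diag(-1,\frac23,\frac23,-\frac13)$. So $\gamma=\langle y_k,F_0\rangle$ satisfies
\[
\gamma''=4n^2\gamma+O(s^{-3}+r^2+T^{-30}).
\]
The functions $r$ and $s^{-1}$ are multiples of $e^{\pm nt}$, and serve as barriers. The maximum principle gives
\begin{equation}\label{gam}
|\gamma|+|\gamma'|+|y_k''|\leq C(s^{-1}+r+T^{-30}).
\end{equation}

To control the other component of $y_k'$, we estimate $\xi=\dv h$ on $\{s\leq T^6\}$, in the unscaled metric of $\cC$. There $|\xi|\leq C/(1+s)$ and $\nabla^*\nabla\xi=O(T^{-30})$, so $\Delta|\xi|^2\geq-CT^{-30}$.

The function $\Delta\rho^2=4e^{-2\nu}$ vanishes only at the corners, and tends to infinity with $s$. A small modification of $\rho^2$ near the corners therefore gives, after scaling, a function $q$ with $\Delta q\geq1$ and $|q|\leq C(1+s)^3$. The maximum principle for $|\xi|^2+CT^{-30}q$ yields $|\xi|^2\leq CT^{-12}$ on $\{s\leq T^6\}$.

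At $s=T^2$, Lemma \ref{zero} and \eqref{gam} now show that $(y_k)_0'$ and $\gamma'$ are $O(T^{-2})$. The functionals $y\mapsto y_0$ and $y\mapsto\langle y,F_0\rangle$ are independent on $\Pi$. Thus $y_k'=O(T^{-2})$ at $s=T^2$. Integrating \eqref{gam} from there gives \eqref{slope}.

In particular, $y'\to0$ as $t\to-\infty$. The same holds as $t\to+\infty$: by symmetry if $\lambda=1$, and because $y$ is bounded and $Q\geq0$ is constant if $\lambda=0$.

\medskip\emph{Step 3: continuity across the wall.} Write $\Omega=\Omega(2,1)$. Apply Proposition \ref{hardy} on $\Omega$ to the entries of $h$. Their means form a matrix $A_k$, which lies in $\Pi$ by symmetry. By Lemma \ref{err},
\begin{equation}\label{hA}
\|(h-A_k)/w\|_{L^2(\Omega)}\leq C\big(1+\|\nabla h\|_{L^2(\Omega)}\big).
\end{equation}
Test \eqref{eig} against $h$, cut off in $1\leq|t|\leq2$. This gives
\[
\int_{|t|\leq1}|\nabla h|^2\leq C+2\int_\Omega\langle\mathring WA_k,A_k\rangle+C\int_\Omega\Theta|h-A_k| .
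\]
For $A,A'\in\Pi$ of bounded size, $\langle\mathring WA,A'\rangle=\sum_{i\neq j}K_{ij}A_iA_j'+O(1+|\cE|)$. So the first integral on the right is bounded, by \eqref{curv}. Since $w\Theta\leq CN$, the second is controlled by \eqref{hA}. It follows that $\int_{|t|\leq1}|\nabla h|^2\leq C$.

Let $A=\lim A_k$. Proposition \ref{hardy}(3) and the bound on $\|h\|_{1,\alpha}$ show that
\begin{equation}\label{cont}
|h-A_k|\to0\quad\text{as }w+a^2/w\to0\text{ in }\Omega,\text{ uniformly in }k .
\end{equation}
Hence $y$ is continuous, $y(0)=A$, and $h_\cS$ tends to $A$ at infinity.

\medskip\emph{Step 4: the jump condition.} Let $A'\in\Pi$ and $\zeta\in C_c^\infty(\R)$. Test \eqref{eig} against $\zeta(t)\chi(R/2m)A'$ and integrate by parts once. The right-hand side tends to zero. We split the left-hand side into three regions. We first let $k\to\infty$, and then $L\to\infty$ and $\tau\to0$.
\begin{itemize}
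\item The region $|t|\geq\tau$ contributes $\int_\R\zeta'\langle y',A'\rangle+\zeta\langle Qy,A'\rangle\,dt$, by Lemma \ref{zero}.
\item On $\Omega(L,\tau)$, the gradient term is $O(\|N\|_{L^2(\Omega(L,\tau))})$, by Step 3. The same bound holds for the error made by replacing $h$ with $A_k$ and $\zeta$ with $\zeta(0)$ in the curvature term. By \eqref{curv}, this region contributes $-2\zeta(0)\langle\cW A,A'\rangle$, where $(\cW A)_i=\sum_{j\neq i}\cW_{ij}A_j$.
\item On $R\leq Lm$, we pass to the limit $h_\cS$ and integrate by parts back. By Lemma \ref{flux} and $4\pi m=2a^2$, this region contributes $\frac83\zeta(0)\langle A,A'\rangle$.
\end{itemize}
One checks that $\cW D=-\frac83D$ and $\cW D'=\frac43D'$. Consequently,
\begin{equation}\label{jump}
y'(0^+)-y'(0^-)=\tfrac83A-2\cW A=2\langle A,D\rangle D .
\end{equation}

\emph{Step 5: conclusion.} Multiply $y''=Qy$ by $y$ and integrate over $\R$. Step 2 and \eqref{jump} give
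\[
\int_\R\big(|y'|^2+\langle Qy,y\rangle\big)dt+2\langle A,D\rangle^2=0 .
\]
So $y$ is a constant multiple of $D'$, orthogonal to $F_0$. Since $\langle D',F_0\rangle\neq0$, we get $y=0$ and $A=0$.

By Lemma \ref{flux} and the reflections, $h_\cS$ is a multiple of $\nabla^2x_0$. It vanishes by the orthogonality in \eqref{eig} if $\lambda=0$, and by the symmetry $t\mapsto-t$ if $\lambda=1$. Together with \eqref{cont} and \eqref{osc}, this shows that $h\to0$ uniformly over every bounded interval of $t$.

On the end, $y_k$ is bounded and $y_k''=Qy_k+O(T^{-30}e^{-3t/2})$. So $|y_k|\leq C|y_k(1)|+CT^{-30}$, and $h\to0$ uniformly there too.

The neck has length $O(T)$ in $t$. Integrating \eqref{slope} and using \eqref{osc}, we get $|h|\leq C/s+o(1)$ on it. Thus $h_\cC$ tends to zero at infinity. By Lemma \ref{rigid}, it is a multiple of $\nabla^2z$, which is odd under $z\mapsto-z$. Hence $h_\cC=0$.

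We have shown that $\sup|h|\to0$, which is a contradiction.\qed

\subsection{Proof of Theorem \ref{inv}}
Let $f\in Y$. We first solve $\mathcal L(h,b,c)=f$ weakly, with $h\in H$.

\emph{The trace, for $\lambda=0$.} The tensor $\Ric'(\hat h)$ is supported in $2\leq t\leq3$. A metric $d\varrho^2+l(\varrho)^2dx_3^2$ has scalar curvature $-2l''/l$, which gives $\int\tr\Ric'(\hat h)=-1$. We choose $b=-\int\tr f$. The remaining source then annihilates the constants. By Proposition \ref{hardy}(1) and the Lax--Milgram theorem, we can solve for $\tr h$, losing a power of $T$.

\emph{The trace, for $\lambda=1$.} Let $u$ be an invariant eigenfunction of $\nabla^*\nabla$, with eigenvalue $\Lambda>0$. Bochner's formula gives
\[
\|\nabla du\|_{L^2}^2=(\Lambda-1)\|du\|_{L^2}^2-\int\cE(du,du).
\]
By \eqref{mult} and Corollary \ref{forms}, $\Lambda\geq\frac52-o(1)$. So, on functions of mean zero, the quadratic form of $\nabla^*\nabla-2$ is at least $\frac19\|\nabla u\|_{L^2}^2\gtrsim T^{-2}\|u\|_H^2$. On constants the operator equals $-2$. Its inverse $H^*\to H$ is therefore bounded by a power of $T$.

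\emph{The trace-free part.} By \eqref{H} and Rellich's theorem, $H$ embeds compactly in $L^2(\Theta d\mu)$. The quadratic form of $P$ differs from $\|h\|_H^2$ by at most $C\int\Theta|h|^2$. Restricted to the trace-free tensors orthogonal to $\psi$, it thus has an eigenbasis, whose elements satisfy \eqref{eig}. Theorem \ref{gap} shows that the restricted form is invertible, with a loss $CT^{30}$. This solves the equation up to a term $c\psi$. Testing against $m^2\psi$, whose $H$-norm is bounded, estimates $c$.

We have obtained $\|h\|_H+|b|+|c|\leq T^C\|f\|_Y$. Lemma \ref{reg} concludes the proof.\qed

\section{Solving the Einstein equations}\label{secsol}

\subsection{The gauged equation}

\begin{prp}\label{fix}
For $k$ large, there is $(h,b,c)\in X\times\R^2$, of norm $\varepsilon\leq T^Ca^{1/2}$, such that $g=g_0+h+b\hat h$ is a smooth metric and
\begin{equation}\label{gauged}
\Ric(g)-\lambda g+S_g\Xi=c\psi,\qquad\Xi=B_{g_0}h .
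\end{equation}
\end{prp}

\begin{proof}
With $u=(h,b,c)$, write the equation as $\cE+\mathcal Lu+\mathcal N(u)=0$. We claim that, for $u$ and $\tilde u$ small,
\begin{equation}\label{quad}
\|\mathcal N(u)-\mathcal N(\tilde u)\|_Y\leq CT\big(a^{1/2}+\|u\|+\|\tilde u\|\big)\|u-\tilde u\| .
\end{equation}

Consider first the region where $\hat h=0$. The formula for $\Ric(g)-\Ric(g_0)$ in terms of the difference of the connections, together with \eqref{id}, gives
\[
\mathcal N=\cE*h+\dv\big(\mathcal A_1(h)*\nabla h\big)+\mathcal A_2(h)*\nabla h*\nabla h .
\]
Here $*$ denotes a contraction, the $\mathcal A_i$ are smooth pointwise functions of $h$, and $\mathcal A_1(0)=0$. The H\"older part of \eqref{quad} follows in the charts. For the $H^*$ part, we integrate the second term by parts. To the other two we apply \eqref{mult}, using $[\cE]\leq Ca^{1/2}$ and $[\,|\nabla h||\nabla\tilde h|\,]\leq C\|h\|_X\|\tilde h\|_X$.

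On the end, for $t\geq3$, we have $g=g_\infty+h_1$ and $\Xi=B_{g_0}h_1$, where
\begin{equation}\label{ginf}
g_\infty=g_0+c_1g_0+c_2D+b\,e^3\otimes e^3
\end{equation}
is flat. So $\mathcal N$ vanishes there when $h_1=0$, and it is at least quadratic in $(c_1,c_2,b,h_1)$. This gives the weighted H\"older bound on the end, and then the $H^*$ bound by \eqref{mult}. The cut-off $\chi(t)$ combines the two regions, which proves \eqref{quad}.

Theorem \ref{inv}, the bound $\|\cE\|_Y\leq CTa^{1/2}$ and the contraction principle give a solution. The system \eqref{gauged} is quasilinear in $h$, with principal part close to $\frac12\nabla^*\nabla$. By elliptic regularity, $h$ is smooth.
\end{proof}

Interior estimates give two further facts. On the end, $|\nabla^jh_1|=O(w^{-3/2-j})$ for all $j$. Over compact subsets of $\{t<0\}$, $g-g_*\to0$ in $C^\infty$.

\subsection{Removing the gauge term and the obstruction}

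\begin{prp}\label{remove}
For $k$ large, $\Xi=0$ and $c\psi=0$. Hence $\Ric(g)=\lambda g$.
\end{prp}

\begin{proof}
Put $\mathfrak b_g(\Xi,Z)=\int\langle G_gS_g\Xi,S_gZ\rangle_g\,d\mu_g$. The Bianchi identity and \eqref{gauged} give
\begin{equation}\label{bianchi}
\mathfrak b_g(\Xi,Z)=c\int\langle G_g\psi,S_gZ\rangle_g\,d\mu_g
\end{equation}
for every $1$-form $Z$ with $|Z|+w|\nabla Z|=O(w)$ on the end. There is no boundary term, since $\Ric(g)=O(w^{-7/2})$ there.

First take $Z=\Xi$. We have $|S_g\Xi-S_{g_0}\Xi|\leq C|\nabla(g-g_0)||\Xi|$. By \eqref{mult} and Corollary \ref{forms}, this has $L^2$ norm at most $CT^2\varepsilon\|\nabla\Xi\|_{L^2}$. Using \eqref{id} for $g_0$, we find
\[
2\mathfrak b_g(\Xi,\Xi)=(1+o(1))\|\nabla\Xi\|_{L^2}^2-\lambda\|\Xi\|_{L^2}^2\geq\tfrac14\|\nabla\Xi\|_{L^2}^2 .
\]
If $\lambda=1$, then $\psi=0$ and we are done. If $\lambda=0$, then $\|\psi\|_{L^2}\asymp m^{-1}$, and
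\begin{equation}\label{one}
\|\nabla\Xi\|_{L^2}\leq C|c|/m .
\end{equation}

Assume now that $\lambda=0$. Let $q(t)$ solve $q''=v^2$, with $q=e^{6t}/36$ for $t\leq0$. Then $\Delta_{g_*}q=1$ and $q'(0)=\frac16$. We multiply $q$ by $\chi(r/\delta^{1/2})$ near the cap, and take $Z=dq$. On $\{t\leq2\}$, $Z$ is bounded and $\nabla Z$ is bounded in $L^2$.

The function $t$ is harmonic for the wall metric and for \eqref{schw}, and $\Delta t=O(a/w)$ on $R\asymp a^{3/2}$. Also $q''|dt|^2-1=O(a+a^2/w)$ on $|t|\leq1$, and $\Delta q=O(1)$ on $r\leq2\delta^{1/2}$. So \eqref{meas} gives $\|\Delta q-1\|_{L^2}\leq Ca^{1/2}$.

Split $\Xi=\Xi_1+\Xi_2$, with $\Xi_2=\chi(t)\Xi$. Then\[
2\mathfrak b_{g_0}(\Xi_1,Z)=\int(\dv\Xi_1)(\Delta q-1)-2\int\cE(\Xi_1,Z)=o(1)\|\nabla\Xi\|_{L^2}.
\]
Replacing $g_0$ by $g$ costs at most $T^C\varepsilon\|\nabla\Xi\|_{L^2}$.

On the end, with $\varrho=e^t$, the form $Z$ is a combination of $\varrho\,d\varrho$ and $d\varrho/\varrho$. So $BSZ=0$ for both flat metrics $g_0$ and $g_\infty$. Therefore $B_gS_gZ=O(\varepsilon\varrho^{-5/2})$. Since $d\mu=\varrho\,d\varrho\,dx$,
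\[
|\mathfrak b_g(\Xi_2,Z)|=\Big|\int\langle\Xi_2,B_gS_gZ\rangle_g\,d\mu_g\Big|\leq C\varepsilon\|\Xi/w\|_{L^2(\mathrm{end})}=o(1)\|\nabla\Xi\|_{L^2}.
\]

On the support of $\psi$, we have $S_gZ=\frac16\nabla^2t+o(m^{-1})$. Moreover $\int\langle\psi,\nabla^2t\rangle\asymp m^{-1}$. Thus \eqref{bianchi} gives $|c|/m\leq o(1)\|\nabla\Xi\|_{L^2}$. With \eqref{one} and Corollary \ref{forms}, this forces $c=0$ and $\Xi=0$.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{closed}}\leavevmode

\emph{Topology and asymptotics.} The rods and the spheres $\{R=m\}$ have codimension two, and their complement has fundamental group $\pi_1(\TT)$. The circles $x_1,x_2$ bound discs in the cap, and the circle $x_3$ bounds a disc in the wall. So $M$ is simply connected.

Each cap has Euler characteristic $2k$, the number of fixed points of its torus action. Each of the $k^2$ surgeries replaces $B^3\times S^1$ by $S^2\times B^2$ and adds $2$.

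If $\lambda=0$, we rescale the coordinates in \eqref{ginf} by constants. Then $g$ satisfies Definition \ref{alg}, with order $3/2$ and angle $\ell(1+o(1))\asymp k^{-5}$. In particular, it is complete.

\medskip\emph{Killing fields.} On a simply connected analytic manifold, local Killing fields extend globally \cite{Nom60}. The isometry group of $g$ is compact, since it preserves the compact set where $|\Rm|$ is maximal. It therefore suffices to exclude a non-trivial isometric circle action. Let $K$ be the generator of such an action.

Near a fixed $t_1\ll0$, the function $|\Rm(g_*)|^2$ has non-zero derivative. So for large $k$, a level set of $|\Rm(g)|^2$ has a component $\Sigma$ which is a graph over $\TT$ near $t=t_1$. The action preserves $\Sigma$. It also preserves the cap $M_1$ bounded by $\Sigma$, and the region $M_2$ beyond $\Sigma$. If $\lambda=1$, we stop $M_2$ at the mirror image of $\Sigma$.

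The form $dx_3$ is smooth and closed on $M_1$, and $dx_1,dx_2$ are smooth and closed on $M_2$. Let $\alpha_i$ be the average of $dx_i$ under the action. It is cohomologous to $dx_i$, and $\alpha_i(K)$ is constant by Cartan's formula.

Since $M_1$ has non-zero Euler characteristic, $K$ has a zero in $M_1$. So $\alpha_3(K)=0$. The curvature on a sphere $\{R=m\}$ is strictly larger than on $\{R=10m\}$. Hence the orbit of a point of that sphere stays in one component of $\{R<10m\}$, where $dx_1$ and $dx_2$ are exact. So $\alpha_1(K)=\alpha_2(K)=0$.

The field $K$ is tangent to $\Sigma$, and it is non-zero on a dense subset of $\Sigma$. It follows that $\alpha_1\wedge\alpha_2\wedge\alpha_3$ vanishes on $\Sigma$. This contradicts
\[
\int_\Sigma\alpha_1\wedge\alpha_2\wedge\alpha_3=\int_\Sigma dx_1\wedge dx_2\wedge dx_3\neq0 .
\]

\emph{Holonomy.} The holonomy group is connected. If it is not $SO(4)$, it is contained in $SO(3)$, or in $U(2)$ for one of the two orientations. The first case gives a parallel vector field, which we have just excluded. In the second case $g$ is K\"ahler--Einstein, so one half of the Weyl tensor has constant norm. The reflection of $x_1$ is an isometry which reverses orientation, so the same is true of the other half. Then $|\Rm|$ is constant. This is false, since it is of order $m^{-2}$ on $\{R=m\}$ and bounded at $t=-1$.\qed

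\end{document}
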